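\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\im}{Im}

\title{The Weeks manifold and the simplicial volume of $\HH^3\times\HH^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the simplicial volume of every closed oriented manifold $M$ covered by $\HH^3\times\HH^2$. It equals $2\Vol(M)/(\pi v_W)$, where $v_W=0.9427\ldots$ is the volume of the Weeks manifold. We deduce an exact formula for the simplicial volume of the product of an arbitrary closed oriented $3$-manifold with a closed oriented surface. The extremal simplex is defined over the cubic field of discriminant $-23$, and its optimality follows from a sharp inequality for the Bloch--Wigner dilogarithm.
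\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The simplicial volume $\|M\|$ of a closed oriented manifold is the infimum of the $\ell^1$-norms of its real fundamental cycles \cite{Gromov}. When $M$ is covered by a symmetric space of non-compact type, $\|M\|$ is a positive multiple of the Riemannian volume, with a constant that depends only on the symmetric space \cite{Gromov,Thurston,LS,BuSL}. Determining this constant is a long-standing problem. To our knowledge it has been solved in two cases only. Gromov and Thurston proved that $\|M\|=\Vol(M)/v_n$ for real hyperbolic manifolds, where $v_n$ is the largest volume of an ideal simplex of $\HH^n$. Bucher \cite{Bu08} proved that $\|M\|=3\Vol(M)/(2\pi^2)$ for $\HH^2\times\HH^2$. For estimates in the cases of the complex hyperbolic plane and of $(\HH^2)^3$, see \cite{Pieters,Meng}.

A related problem is to compute the simplicial volume of a product. For factors of dimensions $m$ and $n$, Gromov's inequalities read
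\begin{equation}\label{gromovprod}
\|M_1\|\,\|M_2\|\le \|M_1\times M_2\|\le \binom{m+n}{m}\|M_1\|\,\|M_2\|.
\end{equation}
Bucher's theorem gives the exact factor $3/2$ for two surfaces, and Heuer and L\"oh \cite{HL} extended this to products of more general classes of degree two. The lower bound in \eqref{gromovprod} was improved in \cite{Bu09} when one factor is a surface. The exact value has remained unknown already for the product of a hyperbolic $3$-manifold with a hyperbolic surface.

In this paper we solve the first problem for $\HH^3\times\HH^2$ and the second one in dimension five. Let $D$ be the Bloch--Wigner dilogarithm, let $u_0$ be the root of $u^3-u+1$ in the upper half-plane, and put
\[
v_W:=D(u_0)=0.942707\ldots
\]
This number is the volume of the Weeks manifold \cite{NY,CFJR}, although the proofs use only the definition just given.

\begin{thm}\label{main}
Let $M$ be a closed connected oriented Riemannian manifold whose universal cover is isometric to $\HH^3\times\HH^2$, both factors having curvature $-1$. Then
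\[
\|M\|=\frac{2}{\pi v_W}\,\Vol(M).
\]
\end{thm}

\begin{thm}\label{product}
Let $N$ be any closed connected oriented $3$-manifold and $\Sigma$ any closed connected oriented surface. Then
\[
\|N\times\Sigma\|=\frac{2v_3}{v_W}\,\|N\|\,\|\Sigma\|,\qquad \frac{2v_3}{v_W}=2.1532\ldots
\]
\end{thm}

For example, the product of the Weeks manifold with a surface of genus $g\ge1$ has simplicial volume exactly $8(g-1)$. Products with a circle have simplicial volume zero, so Theorem \ref{product} completes the computation for all products of dimension five.

The framework, recalled in Section \ref{sectclass}, is that of \cite{Bu08}. One has to find the sup norm of the volume class. Up to the factor $\pi$, this class is represented on $\PP^1(\C)\times\PP^1(\R)$ by the alternated cup product $\Theta$ of the volume cocycle and the orientation cocycle. We show that the norm of the class of $\Theta$ is $v_W/2$.

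The lower bound is proved in Section \ref{sectfield}. It comes from the single ideal simplex
\[
(0,1,z,z^2,z^3,\infty),\qquad z^3=z+1,
\]
placed in $\PP^1(\C)\times\PP^1(\R)$ by the two archimedean places of $\Q(z)$. Each of its six faces has a symmetry which forces equivariant cochains to vanish on it. The use of such symmetries goes back to the smearing argument of \cite{Thurston} and is also central in \cite{Bu08}.

The main difficulty is the upper bound. For $\HH^2\times\HH^2$ the alternated cup product already has the least norm in its class. Here this is false (Remark \ref{notoptimal}), and a correcting coboundary has to be found. In Section \ref{sectcocycle} we distribute the value of $\Theta$ among the six faces of a simplex, and we correct each face by the midpoint of the range of the shares it can receive. The required bound then becomes an inequality in two complex variables (Proposition \ref{key}), which we prove using the concavity of the volume of an ideal tetrahedron in its dihedral angles.

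Section \ref{sectproduct} passes from hyperbolic to arbitrary $3$-manifolds, by means of the transfer of \cite{BBI} and a construction on trees modelled on \cite{BBFIPP}.

\section{The volume class of $\HH^3\times\HH^2$}\label{sectclass}

This section reduces Theorem \ref{main} to a statement about an explicit cocycle, and evaluates that cocycle. Cochains are homogeneous and real valued. The norm $\|\cdot\|_\infty$ of a cohomology class is the infimum of the sup norms of its representatives. We refer to \cite{Frigerio} for bounded cohomology.

\subsection{Cocycles on boundaries}\label{sectboundary}

Let $G=\PSL_2(\C)\times\PSL_2(\R)$, and let $\omega\in H^5_c(G,\R)$ be the continuous cohomology class which corresponds to the volume form under the van Est isomorphism. We use the proportionality principle in the following form.

\begin{thm}[Bucher {\cite[Theorem 2]{BuProp}}]\label{proportion}
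For $M$ as in Theorem \ref{main}, one has $\|M\|=\Vol(M)/\|\omega\|_\infty$.
\end{thm}

Suppose that a group acts on a measurable space $B$, and let $\nu$ be a probability measure on $B$. A bounded measurable invariant cochain $F$ on $B$ gives the group cochain
\[
F_\nu(g_0,\dots,g_n)=\int F(g_0p_0,\dots,g_np_n)\,d\nu(p_0)\cdots d\nu(p_n).
\]
The map $F\mapsto F_\nu$ commutes with the coboundary $\delta$. If $F$ is a cocycle, the usual prism homotopy shows that the class of $F_\nu$ in the bounded cohomology of the abstract group does not depend on $\nu$. When $G$ acts on $\PP^1(\C)\times\PP^1(\R)$ and $\nu$ is the product of the round measures, $F_\nu$ is continuous.

\subsection{Cross-ratios and the dilogarithm}

We recall some standard facts \cite{Thurston,Zagier}. For $\im u>0$, let $\alpha(u),\beta(u),\gamma(u)$ be the angles of the Euclidean triangle $(0,1,u)$ at the vertices $0,1,u$ respectively. Thus $\alpha(u)=\arg u$ and $\gamma(u)=\arg(1-1/u)$. One has
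\[
D(u)=\Lambda(\alpha)+\Lambda(\beta)+\Lambda(\gamma),\qquad \Lambda(x)=-\int_0^x\log|2\sin s|\,ds .
\]
The function $D$ is positive on the upper half-plane and satisfies $D(\bar u)=D(1/u)=-D(u)$. Its maximum is $v_3=1.01494\ldots$

We normalize the cross-ratio by
\[
[a,b,c,d]=\frac{(a-d)(c-b)}{(a-b)(c-d)},
\]
so that $[d,c,b,a]=[a,b,c,d]=[b,c,d,a]^{-1}$. Put $V(a,b,c,d)=D([a,b,c,d])$ for distinct points of $\PP^1(\C)$, and $V=0$ on all other quadruples. Then $V$ is an alternating $\PSL_2(\C)$-invariant cocycle. We orient $\HH^3$ so that $V$ is the signed volume of ideal tetrahedra.

For a quintuple $y=(y_1,\dots,y_5)$, with indices modulo $5$, put
\[
d_j=V(y_{j+1},y_{j+2},y_{j+3},y_{j+4}).
\]
The cocycle identity reads
\begin{equation}\label{fiveterm}
d_1+d_2+d_3+d_4+d_5=0 .
\end{equation}
If the five points are distinct, then $d_j=D(u_j)$, where
\begin{equation}\label{pentagon}
u_j=[y_{j+1},y_{j+2},y_{j+3},y_{j+4}],\qquad\text{and one has}\qquad 1-u_j=u_{j+2}u_{j+3}.
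\end{equation}

\subsection{The cup product on a hexagon}

Let $\Or$ be the orientation cocycle of the circle $\PP^1(\R)$. It is alternating and equals $1$ on increasing triples. For any alternating $3$-cocycle $V$ on a set $X$, define a $5$-cocycle $\Theta=\Alt(V\cup\Or)$ on $X\times\PP^1(\R)$ by
\[
\Theta\big((x_i,r_i)_{0\le i\le5}\big)=\frac1{720}\sum_{\tau\in S_6}\sgn(\tau)\,V(x_{\tau0},x_{\tau1},x_{\tau2},x_{\tau3})\Or(r_{\tau3},r_{\tau4},r_{\tau5}).
\]
For $X=\PP^1(\C)$, the cocycles $V$ and $\pi\Or$ represent the volume classes of $\HH^3$ and $\HH^2$. The van Est isomorphism is multiplicative, and alternation acts trivially in cohomology. Hence, for the product $\nu$ of the round measures,
\begin{equation}\label{omega}
\omega=\pi\,[\Theta_\nu].
\end{equation}
As in \cite{Bu08,HL}, the sum defining $\Theta$ simplifies when the points on the circle are put in cyclic order.

\begin{lem}\label{hexagon}
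Suppose that $r_0,\dots,r_5$ are distinct and in positive cyclic order. With indices modulo $6$, put
\[
A_i=V(x_i,x_{i+1},x_{i+2},x_{i+3}),\qquad C_i=V(x_i,x_{i+2},x_{i+3},x_{i+4}).
\]
Then
\[
10\,\Theta=\frac13\sum_{i=0}^5(-1)^i(2A_i+C_i).
\]
\end{lem}

\begin{proof}
For $i\ne j$ put $f_{ij}=\sgn(\tau)V(x_{\tau0},\dots,x_{\tau3})$, where $\tau$ is any permutation with $\tau4=i$ and $\tau5=j$. Put $f_{ii}=0$. Then $f_{ji}=-f_{ij}$, and the cocycle identity gives $\sum_if_{ij}=0$ for each $j$. Let $s_{ij}=\sgn(j-i)$ and $S=\sum_{i<j}f_{ij}$. Since $\Or(r_a,r_i,r_j)=s_{ai}+s_{ij}+s_{ja}$, we have
\[
720\,\Theta=6\sum_{a,i,j\ \mathrm{distinct}}f_{ij}(s_{ai}+s_{ij}+s_{ja}).
\]
The middle term contributes $8S$ to the sum. The first contributes $\sum_{i,j}f_{ij}\big(\sum_as_{ai}-s_{ji}\big)=2S$, and likewise the third contributes $2S$. Thus $10\,\Theta=S$. Next, $\sum_{i<j}(j-i)f_{ij}=\sum_jj\sum_if_{ij}=0$, so that
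\[
S=\sum_{i<j}\Big(1-\frac{j-i}3\Big)f_{ij}=\frac23\sum_{i\in\Z/6}f_{i,i+1}+\frac13\sum_{i\in\Z/6}f_{i,i+2}.
\]
Finally $f_{i+4,i+5}=(-1)^iA_i$ and $f_{i+5,i+1}=(-1)^iC_i$, because a $6$-cycle is odd and a $5$-cycle is even.
\end{proof}

\begin{rem}\label{notoptimal}
Let $\zeta=e^{2\pi\sqrt{-1}/3}$ and $q=\sin(\pi/15)/\sin(4\pi/15)$. Take $x_j=\zeta^j$ for even $j$ and $x_j=q\zeta^j$ for odd $j$. These points span an ideal triangular prism, and Lemma \ref{hexagon} gives $\Theta=\Lambda(\pi/5)=0.4986\ldots$ This exceeds $v_W/2=0.4713\ldots$, so $\Theta$ will not be an optimal representative of its class. We make no further use of this example.
\end{rem}

\section{The cubic field of discriminant $-23$}\label{sectfield}

We now prove that $\|\omega\|_\infty\ge\pi v_W/2$. Let $K=\Q(z)$ with $z^3=z+1$. We embed $K$ in $\R$ by sending $z$ to the real root $\rho=1.324717\ldots$, and in $\C$ by sending $z$ to $-u_0$. This embeds $Y=\PP^1(K)$ in $\PP^1(\C)\times\PP^1(\R)$.

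Let $\Gamma=\PGL_2(K)$, and let $\varepsilon:\Gamma\to\{\pm1\}$ be the sign of the determinant at the real place. Write $\R_\varepsilon$ for the corresponding $\Gamma$-module. A cochain $F$ on $Y$ is called \emph{equivariant} if $F(gy)=\varepsilon(g)F(y)$ for all $g\in\Gamma$ and all tuples $y$. The restriction of $\Theta$ to $Y$ is equivariant.

\subsection{An ideal simplex with symmetric faces}

In $K$ one has
\begin{equation}\label{units}
z-1=z^{-4},\qquad z^2-1=z^{-1},\qquad z^3-1=z.
\end{equation}
Hence all differences of distinct elements of $\{0,1,z,z^2,z^3\}$ are units. Sequences with this property were studied by Lenstra \cite{Lenstra} in connection with Euclidean number fields.

\begin{lem}\label{simplex}
Let $\sigma=(x_0,\dots,x_5)=(0,1,z,z^2,z^3,\infty)\in Y^6$.

$(i)$ One has $\Theta(\sigma)=v_W/2$.

$(ii)$ Every alternating equivariant $4$-cochain on $Y$ vanishes on each face of $\sigma$.
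\end{lem}

\begin{proof}
$(i)$ At the real place the six points are in positive cyclic order. Substitution using \eqref{units} gives
\[
[x_i,x_{i+1},x_{i+2},x_{i+3}]=\begin{cases}-z&i\text{ even},\\-z^4&i\text{ odd},\end{cases}
\qquad
[x_i,x_{i+2},x_{i+3},x_{i+4}]=\begin{cases}-z&i\text{ even},\\-z^{-1}&i\text{ odd}.\end{cases}
\]
These values and \eqref{pentagon} determine the cross-ratios of the face $(x_{i+1},\dots,x_{i+5})$:
\begin{equation}\label{faces}
(u_1,\dots,u_5)=\begin{cases}(-z,\,-z,\,-z^4,\,-z^{-1},\,-z^4)&i\text{ even},\\(-z^4,\,-z^{-1},\,-z^4,\,-z,\,-z)&i\text{ odd}.\end{cases}
\end{equation}
At the complex place $D(-z)=v_W$ and $D(-z^{-1})=-v_W$, so \eqref{fiveterm} yields $D(-z^4)=-v_W/2$. Therefore $2A_i+C_i$ equals $3v_W$ for even $i$ and $-2v_W$ for odd $i$. Lemma \ref{hexagon} gives $10\,\Theta(\sigma)=5v_W$.

$(ii)$ By \eqref{faces}, each face has a cyclic rotation $y=(y_1,\dots,y_5)$ with $u_1=u_2$, that is,
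\[
[y_2,y_3,y_4,y_5]=[y_1,y_5,y_4,y_3].
\]
So some $g\in\Gamma$ sends $(y_2,y_3,y_4,y_5)$ to $(y_1,y_5,y_4,y_3)$. Its square fixes three points, hence $g^2=1$ and $gy_1=y_2$. As $g$ fixes $y_4$ and exchanges $y_3$ with $y_5$, it reverses the orientation of the real circle, so $\varepsilon(g)=-1$. The permutation $(12)(35)$ is even. An alternating equivariant cochain $\eta$ thus satisfies $\eta(y)=\eta(gy)=-\eta(y)$.
\end{proof}

\subsection{The lower bound}

To use $\sigma$ as a cycle, we need to know that cochains on $Y$ compute ordinary cohomology as well as bounded cohomology.

\begin{lem}\label{resolution}
Pull-back along an orbit map $\Gamma\to Y$ has the following properties.

$(i)$ It identifies the cohomology of the complex of equivariant cochains on $Y$ with $H^*(\Gamma,\R_\varepsilon)$.

$(ii)$ It identifies the cohomology of the bounded subcomplex isometrically with $H_b^*(\Gamma,\R_\varepsilon)$.
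\end{lem}

\begin{proof}
$(i)$ The modules of all functions $Y^{n+1}\to\R_\varepsilon$ form a resolution of $\R_\varepsilon$. By Shapiro's lemma they are $\Gamma$-acyclic, provided that the stabilizer of each tuple has no cohomology with coefficients in $\R_\varepsilon$ in positive degrees. Such a stabilizer is trivial, or conjugate to the diagonal group $K^\times$, or conjugate to the affine group $K\rtimes K^\times$.

For the additive group of $K$ one has $H^q(K,\R)=\operatorname{Hom}(\bigwedge^q_\Q K,\R)$. The element $-2\in K^\times$ therefore acts on $H^q(K,\R)\otimes\R_\varepsilon$ by the scalar $-(-2)^{-q}$, which differs from $1$ for every $q\ge0$. Since central elements act trivially on group cohomology, we obtain
\[
H^p\big(K^\times,H^q(K,\R)\otimes\R_\varepsilon\big)=0\qquad\text{for all }p,q\ge0.
\]
The case $q=0$ treats the diagonal group. The Hochschild--Serre spectral sequence then treats the affine group.

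$(ii)$ Point stabilizers are solvable, hence amenable. Bounded cochains on a set with amenable stabilizers compute bounded cohomology isometrically \cite[Chapter 4]{Frigerio}.
\end{proof}

\begin{prop}\label{lower}
One has $\|\omega\|_\infty\ge\pi v_W/2$.
\end{prop}

\begin{proof}
Let $\xi\in H^5(\Gamma,\R_\varepsilon)$ be the class defined by $\Theta$ on $Y$. The subgroup $\Gamma^+=\ker\varepsilon$ maps to $G$. By \eqref{omega} and the independence of the measure noted in \S\ref{sectboundary}, the pull-back of $\omega$ to $\Gamma^+$ is the restriction of $\pi\xi$. The normalized transfer from $\Gamma^+$ to $\Gamma$ is a left inverse of restriction and does not increase norms. Hence $\|\omega\|_\infty\ge\pi\|\xi\|_\infty$.

By Lemma \ref{resolution}, $\|\xi\|_\infty$ is the infimum of the sup norms of the bounded cocycles $F=\Theta+\delta\eta$ on $Y$, where $\eta$ is equivariant but possibly unbounded. For such an $F$, Lemma \ref{simplex} gives
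\[
\|F\|_\infty\ge(\Alt F)(\sigma)=\Theta(\sigma)+(\delta\Alt\eta)(\sigma)=v_W/2.\qedhere
\]
\end{proof}

\section{An optimal cocycle}\label{sectcocycle}

In this section we construct a bounded invariant cochain $b$ such that $|\Theta-\delta b|\le v_W/2$ almost everywhere. We first collect linear upper bounds for $D$. From these we derive an inequality for two tetrahedra with a common face, which controls all configurations of five points. The last step goes from five points to six.

Throughout, $x_+=\max(x,0)$ and
\[
\kappa=\tfrac12\log\rho=0.140599\ldots,\qquad c=1.28,\qquad\text{so that}\quad 0.17996<\kappa c<0.17997 .
\]
The value of $\kappa$ is dictated by the simplex $\sigma$, while $c$ is a convenient cutoff.

\subsection{Tangent planes to the volume function}

For real numbers $p,q$ put
\[
m(p,q)=\sup_{\im u>0}\big(D(u)-p\kappa\,\alpha(u)+q\kappa\,\gamma(u)\big).
\]
The concavity used in the next lemma is the one underlying Rivin's variational principle \cite{Rivin}.

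\begin{lem}\label{tangent}
$(i)$ If there is a nondegenerate triangle whose sides opposite to $\alpha,\beta,\gamma$ have lengths $e^{-p\kappa},1,e^{q\kappa}$, then the supremum $m(p,q)$ is attained at its angles.

$(ii)$ One has $m(2,1)=v_W$.

$(iii)$ For $\im u>0$ one has $D(u)\le2\Lambda(\alpha(u)/2)$.
\end{lem}

\begin{proof}
$(i)$ In the coordinates $(\alpha,\beta)$, the Hessian of $-D$ is
\[
\begin{pmatrix}\cot\alpha+\cot\gamma&\cot\gamma\\ \cot\gamma&\cot\beta+\cot\gamma\end{pmatrix}.
\]
It has positive diagonal entries and determinant $1$. So the function to be maximized is concave, and any critical point is a global maximum. Since $\Lambda'(x)=-\log(2\sin x)$, the critical points are given by $\sin\alpha:\sin\beta:\sin\gamma=e^{-p\kappa}:1:e^{q\kappa}$. The law of sines completes the argument.

$(ii)$ The roots of $u^3-u+1$ are $u_0,\bar u_0,-\rho$, so $|u_0|=e^{-\kappa}$. From $u_0-1=u_0^3$ we see that the triangle $(0,1,u_0)$ has sides $e^{-3\kappa},e^{-\kappa},1$. It is therefore the extremal triangle for $(p,q)=(2,1)$. Moreover $1-1/u_0=u_0^2$, whence $\gamma(u_0)=2\alpha(u_0)$ and $m(2,1)=D(u_0)$.

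$(iii)$ For fixed $\alpha$, concavity and symmetry show that $D$ is largest when $\beta=\gamma$. Its value there is $\Lambda(\alpha)+2\Lambda(\frac{\pi-\alpha}{2})=2\Lambda(\alpha/2)$, by the duplication formula for $\Lambda$.
\end{proof}

We need eight further values of $m$. By Lemma \ref{tangent}$(i)$, each is an evaluation at one explicit triangle. Its angles are given by the law of cosines, and $\Lambda$ is given on $(0,\pi)$ by
\[
\Lambda(x)=x(1-\log2x)+\sum_{n\ge1}\frac{\zeta(2n)}{n(2n+1)\pi^{2n}}\,x^{2n+1}.
\]
The entries below are correct to within $10^{-4}$.
\[
\begin{array}{c|ccc|c}
(p,q)&\alpha&\gamma&D&m(p,q)\\ \hline
(0,1)&0.9576&1.2264&1.0019&1.1744\\
(2,0)&0.7741&1.1838&0.9788&0.7611\\
(2,2)&0.6011&1.6937&0.8526&1.1598\\
(2,3)&0.4431&2.0944&0.6654&1.4242\\
(3,1)&0.6041&1.4903&0.8962&0.8509\\
(3,2)&0.5003&1.8209&0.7815&1.0825\\
(4,0)&0.5778&1.2819&0.8974&0.5725\\
(4,1)&0.5179&1.5708&0.8426&0.7722
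\end{array}
\]
Put $m^*(p,q)=\max\big(m(p,q+1),\,m(p,q)+\kappa c\big)$. Then, for $\im u>0$,
\begin{equation}\label{mstar}
D(u)+\kappa\max(\gamma,c)-p\kappa\alpha+q\kappa\gamma\le m^*(p,q).
\end{equation}
Since $m(2,0)+\kappa c<0.942<v_W$, Lemma \ref{tangent}$(ii)$ gives the exact value
\begin{equation}\label{exact}
m^*(2,0)=v_W .
\end{equation}
The table also gives
\begin{equation}\label{numerical}
m^*(2,1)<1.161,\quad m^*(3,1)<1.083,\quad m^*(2,2)<1.425,\quad m^*(4,0)<0.773 .
\end{equation}

\subsection{An inequality for two tetrahedra}

Let $h(x)=\min\big(\frac1{10},\,\kappa(x-c)_+\big)$. Define a function $k$ on $\C\setminus\{0,1\}$ by
\[
k(u)=\begin{cases}h(\gamma(u))-h(\beta(u))&\text{if }\im u>0,\\[2pt] \frac1{10}\sgn(1-|u|)&\text{if }\im u\le0.\end{cases}
\]
The inversion $u\mapsto1/\bar u$ preserves the upper half-plane and exchanges $\beta$ with $\gamma$. Hence
\begin{equation}\label{ksym}
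|k|\le\tfrac1{10},\qquad k(1/\bar u)=-k(u).
\end{equation}

\begin{prop}\label{key}
Let $u_1,u_2\in\C\setminus\{0,1\}$ and suppose that $t=u_1u_2\ne1$. Then
\[
\Phi:=D(u_1)+D(u_2)+k(u_1)+k(u_2)+2k(1-\bar t\,)\le2v_W .
\]
\end{prop}

\begin{proof}
Note that $2v_W>1.8854$. If $D(u_1)+D(u_2)\le1.48$, the claim follows from \eqref{ksym}. We may thus assume that $D(u_1)+D(u_2)>1.48$. Since $v_3<1.48$, both $u_1$ and $u_2$ then lie in the upper half-plane. Write $\alpha_j,\gamma_j$ for their angles and put $\theta=\alpha_1+\alpha_2$, which is an argument of $t$.

The function $\Lambda$ is concave on $[0,\pi/2]$, with its maximum at $\pi/6$. Lemma \ref{tangent}$(iii)$ gives $D(u_1)+D(u_2)\le4\Lambda(\theta/4)$. As $4\Lambda(0.15)<1.33$ and $4\Lambda(3\pi/8)<1.05$, it follows that
\[
0.6<\theta<3\pi/2 .
\]
When $\theta<\pi$, put $\tau=\gamma(t)$. The map $u\mapsto1-\bar u$ is the reflection exchanging $0$ and $1$, so
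\begin{equation}\label{kt}
k(1-\bar t\,)=h(\tau)-h(\theta)\qquad(\theta<\pi).
\end{equation}
Let $\theta_*=c+1/(10\kappa)=1.991\ldots$ be the point where $h$ reaches its maximum.

\smallskip
\emph{Case 1: $\theta\ge\theta_*$.} We claim that $k(1-\bar t\,)=-\frac1{10}$. If $\theta<\pi$, this follows from \eqref{kt}, because $\tau<\pi-\theta_*<c$. If $\pi\le\theta<3\pi/2$, it holds because $\im(1-\bar t\,)\le0$ and $|1-\bar t\,|>1$. On the other hand,
\[
D(u_j)+k(u_j)\le D(u_j)+\kappa(\gamma_j-c)_+\le\max\big(v_3,\,m(0,1)-\kappa c\big)=v_3 .
\]
Hence $\Phi\le2v_3-0.2<1.83$.

\smallskip
In the remaining cases $\theta<\theta_*$, so $h(\theta)\ge\kappa(\alpha_1+\alpha_2-c)$. Together with \eqref{kt} and $k(u_j)\le\kappa(\gamma_j-c)_+$, this gives
\begin{equation}\label{phibound}
\Phi\le\sum_{j=1}^2\Big(D(u_j)+\kappa\max(\gamma_j,c)-2\kappa\alpha_j\Big)+2\kappa(\tau-c)_+ .
\end{equation}

\emph{Case 2: $\theta<\theta_*$ and $\tau\le c$.} By \eqref{phibound}, \eqref{mstar} and \eqref{exact}, we have $\Phi\le2m^*(2,0)=2v_W$.

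\smallskip
\emph{Case 3: $\theta<\theta_*$ and $\tau>c$.} Here $\beta(t)=\pi-\theta-\tau<\pi-0.6-c<c<\tau$, and so $|t|<1$. The two ratios
\[
\frac{|1-u_1|}{|u_1|\,|1-u_2|},\qquad\frac{|1-u_2|}{|u_2|\,|1-u_1|}
\]
have product $1/|t|>1$. After exchanging $u_1$ and $u_2$ if necessary, we may assume that the first is at least $1$. Write
\[
1-\frac1t=P+Q,\qquad P=1-\frac1{u_2},\qquad Q=\frac1{u_2}\Big(1-\frac1{u_1}\Big).
\]
Then $|Q|\ge|P|$, and the principal arguments of $P$, $Q$ and $P+Q$ are $\gamma_2$, $\gamma_1-\alpha_2$ and $\tau$ respectively.

Suppose first that $\gamma_1-\alpha_2\le\gamma_2$. The difference $\gamma_2+\alpha_2-\gamma_1$ of the two arguments lies in $[0,\pi)$. Since $|Q|\ge|P|$, the direction of $P+Q$ lies between that of $Q$ and the bisector. Thus $2\tau\le\gamma_1+\gamma_2-\alpha_2$. By \eqref{phibound}, \eqref{mstar} and \eqref{numerical},
\[
\Phi\le m^*(2,1)+m^*(3,1)-2\kappa c<1.161+1.083-0.3599=1.8841 .
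\]
Suppose next that $\gamma_1-\alpha_2>\gamma_2$. Both arguments now lie in $(0,\pi)$, so $\tau\le\gamma_1-\alpha_2$. In the same way,
\[
\Phi\le m^*(2,2)+m^*(4,0)-2\kappa c<1.425+0.773-0.3599<1.84 .
\]
Both bounds are smaller than $2v_W$.
\end{proof}

\subsection{From five points to six}

For a quadruple of distinct points of $\PP^1(\C)$ with cross-ratio $u$, put $k^+=k(u)$ and $k^-=k(\bar u)$. Put $k^\pm=0$ on all other quadruples. The argument below involves only five points at a time. We state it in the generality needed in Section \ref{sectproduct}.

\begin{defn}\label{modelled}
A set $X$ with three functions $V,k^+,k^-:X^4\to\R$ is \emph{modelled on $\PP^1(\C)$} if, for every $x\in X^5$, there is $y\in\PP^1(\C)^5$ such that each of the three functions takes the same value on $(x_{i_1},\dots,x_{i_4})$ as its namesake on $(y_{i_1},\dots,y_{i_4})$, for all indices $i_1,\dots,i_4$.
\end{defn}

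For such an $X$, the function $V$ is a bounded alternating cocycle, so $\Theta$ and the numbers $d_j$ are defined. For $y\in X^5$ and a sign $e=\pm$, put
\begin{align*}
L(y)&=\tfrac13(d_1-d_5)+\tfrac16(d_2-d_4),\\
\psi^e(y)&=eL(y)+\tfrac56\big(k^e(y_3,y_4,y_5,y_1)-k^e(y_1,y_2,y_3,y_5)\big).
\end{align*}
Let $Ry=(y_2,y_3,y_4,y_5,y_1)$ and $\Psi^e(y)=\max_{n\in\Z/5}\psi^e(R^ny)$.

\begin{lem}\label{shares}
Let $X$ be modelled on $\PP^1(\C)$.

$(i)$ For every $y\in X^5$ one has $\Psi^+(y)+\Psi^-(y)\le\frac53v_W$.

$(ii)$ In the situation of Lemma \ref{hexagon}, let $y^i=(x_{i+1},\dots,x_{i+5})$. Let $e$ be a sign and put $e_i=(-1)^ie$. Then
\[
10\,e\,\Theta=\sum_{i=0}^5\psi^{e_i}(y^i).
\]
\end{lem}

\begin{proof}
$(i)$ We may assume that $X=\PP^1(\C)$. Complex conjugation of $y$ exchanges $\psi^+$ and $\psi^-$. After rotating $y$, and conjugating it if necessary, it is therefore enough to show that
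\[
E_n:=\tfrac65\big(\psi^+(y)+\psi^-(R^ny)\big)\le2v_W\qquad\text{for }n=0,1,2 .
\]
By \eqref{fiveterm},
\[
L(y)-L(Ry)=\tfrac23d_1-\tfrac16(d_2+d_3+d_4+d_5)=\tfrac56d_1 .
\]
So $E_n$ is the sum of $d_1+\dots+d_n$ and four terms of absolute value at most $\frac1{10}$. For $n\le1$ this gives $E_n\le v_3+0.4<2v_W$. The same bound holds for $n=2$ if two of the points coincide. Indeed, $y_1=y_2$ implies $d_1+d_2=0$, and any other coincidence makes $d_1$ or $d_2$ vanish.

If the five points are distinct, then
\[
E_2=D(u_1)+D(u_2)+k(u_2)-k(1/u_4)+k(\bar u_4)-k(1/\bar u_1).
\]
By \eqref{pentagon} we have $u_4=1-u_1u_2$. In view of \eqref{ksym}, $E_2$ is thus the quantity $\Phi$ of Proposition \ref{key}.

$(ii)$ For the quintuple $y^i$ one has $d_1=A_{i+2}$, $d_5=A_{i+1}$, $d_2=-C_{i+1}$ and $d_4=C_{i-1}$. Lemma \ref{hexagon} therefore gives $\sum_i(-1)^iL(y^i)=10\,\Theta$. The first term in $k^{e_i}$ of $\psi^{e_i}(y^i)$ is evaluated on $(x_{i+3},x_{i+4},x_{i+5},x_{i+1})$. So is the second such term of $\psi^{e_{i+2}}(y^{i+2})$, with the opposite coefficient. As $e_{i+2}=e_i$, all these terms cancel in pairs.
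\end{proof}

We can now define the correcting cochain on $X\times\PP^1(\R)$. If $r_1,\dots,r_5$ are distinct and in positive cyclic order, put
\[
b\big((y_1,r_1),\dots,(y_5,r_5)\big)=\tfrac1{20}\big(\Psi^+(y)-\Psi^-(y)\big).
\]
This expression is invariant under cyclic rotations, which are even permutations. It therefore extends uniquely to an alternating function on the quintuples with distinct $r_j$. Put $b=0$ on the remaining quintuples. The cochain $b$ is bounded. It is invariant under $\PSL_2(\R)$ and under every bijection of $X$ preserving $V$ and $k^\pm$.

\begin{prop}\label{upper}
Let $X$ be modelled on $\PP^1(\C)$. Then $|\Theta-\delta b|\le v_W/2$ on all sextuples in $X\times\PP^1(\R)$ whose circle coordinates are distinct.
\end{prop}

\begin{proof}
Since $\Theta-\delta b$ is alternating, we may assume that the circle coordinates are in positive cyclic order. For either sign $e$, Lemma \ref{shares} gives
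\begin{align*}
10\,e\,(\Theta-\delta b)&=\sum_{i=0}^5\Big(\psi^{e_i}(y^i)-\tfrac12\big(\Psi^{e_i}(y^i)-\Psi^{-e_i}(y^i)\big)\Big)\\
&\le\sum_{i=0}^5\tfrac12\big(\Psi^+(y^i)+\Psi^-(y^i)\big)\le5v_W .\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{norm}
The volume class of $\HH^3\times\HH^2$ has norm $\|\omega\|_\infty=\pi v_W/2$.
\end{thm}

\begin{proof}
Take $X=\PP^1(\C)$ and let $\nu$ be the product of the round measures. The cochain $b$ is Borel and $G$-invariant. By \eqref{omega}, the continuous cocycle $\pi(\Theta-\delta b)_\nu$ represents $\omega$. In the integral defining it, the circle coordinates are almost surely distinct. Proposition \ref{upper} thus gives $\|\omega\|_\infty\le\pi v_W/2$. The opposite inequality is Proposition \ref{lower}.
\end{proof}

Theorem \ref{main} follows from Theorems \ref{proportion} and \ref{norm}.

\section{Products with arbitrary $3$-manifolds}\label{sectproduct}

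It remains to prove Theorem \ref{product}. If $\Sigma$ has genus at most one, both sides vanish by \eqref{gromovprod}. We therefore fix a hyperbolic structure on $\Sigma$, whose area is $\pi\|\Sigma\|$. For a closed oriented hyperbolic $3$-manifold $N_0$, Theorem \ref{main} already gives
\begin{equation}\label{hypcase}
\|N_0\times\Sigma\|=\frac{2}{v_W}\Vol(N_0)\,\|\Sigma\| .
\end{equation}
We shall show that the hyperbolic pieces of a general $N$ contribute additively.

\subsection{Decomposition and transfer}

By geometrization, $N$ contains a finite union $F$ of disjoint spheres and incompressible tori with the following property. Cut $N$ along $F$ and fill the boundary spheres with balls. Then each resulting piece $N_j$ is either Seifert fibered, or has an interior carrying a complete hyperbolic metric of finite volume. By adding a sphere that bounds a ball, we may assume that $F$ is not empty. Let $J$ index the hyperbolic pieces. The Seifert pieces have relative simplicial volume zero, and one has \cite{Gromov,Thurston,Soma}
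\begin{equation}\label{soma}
v_3\|N\|=\sum_{j\in J}\Vol(N_j).
\end{equation}

Put $\Pi=\pi_1(N)$ and $G_1=\PSL_2(\C)$. For $j\in J$, we regard $\Gamma_j=\pi_1(N_j)$ both as a subgroup of $\Pi$ and as a lattice in $G_1$, compatibly with the orientations. We identify the bounded cohomology of a space isometrically with that of its fundamental group \cite{Gromov}.

Choose a $\Gamma_j$-equivariant Borel map $\ell:G_1\to\Gamma_j$. The transfer $H_b^3(\Gamma_j)\to H^3_{cb}(G_1)$ is induced by the cochain map
\begin{equation}\label{transfer}
\varphi\longmapsto\Big((g_0,\dots,g_3)\mapsto\int_{\Gamma_j\backslash G_1}\varphi\big(\ell(gg_0),\dots,\ell(gg_3)\big)\,dg\Big),
\end{equation}
where $dg$ is the invariant probability measure. It is a left inverse of restriction. For $\varphi\in H_b^3(\Pi)$, the transfer of $\varphi|_{\Gamma_j}$ maps to a multiple of the volume class in the one-dimensional space $H^3_c(G_1)$. Let $\lambda_j(\varphi)$ be the coefficient.

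The boundary tori have amenable fundamental groups, so $H_b^3(\Gamma_j)\cong H^3_b(N_j,\partial N_j)$. Under this identification, Bucher, Burger and Iozzi \cite[\S3.2]{BBI} prove that
\begin{equation}\label{bbi}
\big\langle\varphi|_{\Gamma_j},[N_j,\partial N_j]\big\rangle=\lambda_j(\varphi)\Vol(N_j).
\end{equation}

\begin{lem}\label{pairing}
For every $\varphi\in H^3_b(\Pi)$ one has $\langle\varphi,[N]\rangle=\sum_{j\in J}\lambda_j(\varphi)\Vol(N_j)$.
\end{lem}

\begin{proof}
The bounded cohomology of $F$ vanishes in positive degrees, so $\varphi$ lifts uniquely to $H_b^3(N,F)$. The image of $[N]$ in $H_3(N,F)$ is the sum of the relative fundamental classes of the components of the cut manifold. Hence $\langle\varphi,[N]\rangle$ is the sum of the corresponding relative pairings. The same reasoning shows that filling in balls does not change these pairings. The Seifert pieces contribute zero because their relative simplicial volume vanishes. The hyperbolic pieces contribute \eqref{bbi}.
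\end{proof}

\begin{prop}\label{produpper}
One has $\|N\times\Sigma\|\le(2v_3/v_W)\|N\|\,\|\Sigma\|$.
\end{prop}

\begin{proof}
By duality \cite{Gromov,Frigerio}, it suffices to bound $\langle f,[N\times\Sigma]\rangle$ for every $5$-cocycle $f$ on $\Pi\times\pi_1(\Sigma)$ with $\|f\|_\infty\le1$. Fix a cycle $s$ of the group $\pi_1(\Sigma)$ representing $[\Sigma]$. Using the shuffle product, define the slant product $\varphi=f/s$ by $\varphi(a)=f(a\times s)$. This is a bounded $3$-cocycle on $\Pi$, and $\langle f,[N\times\Sigma]\rangle=\langle\varphi,[N]\rangle$.

Let $j\in J$. Restrict $f$ to $\Gamma_j\times\pi_1(\Sigma)$ and apply the averaging \eqref{transfer} in the first factor. We obtain a cocycle $f_j$ on $G_1\times\pi_1(\Sigma)$ with $\|f_j\|_\infty\le1$, such that $f_j/s$ is the transfer of $\varphi|_{\Gamma_j}$. Now restrict $f_j$ to $\pi_1(N_0)\times\pi_1(\Sigma)$, for any closed oriented hyperbolic $3$-manifold $N_0$. This gives
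\[
\lambda_j(\varphi)\Vol(N_0)=\langle f_j,[N_0\times\Sigma]\rangle\le\|N_0\times\Sigma\| .
\]
By \eqref{hypcase}, $\lambda_j(\varphi)\le2\|\Sigma\|/v_W$. Lemma \ref{pairing} and \eqref{soma} complete the proof.
\end{proof}

\subsection{A cocycle on the dual tree}

Let $T$ be the tree dual to the preimage of $F$ in the universal cover of $N$, and let $X$ be its countable set of edges. Call a vertex \emph{hyperbolic} if it lies over a piece $N_j$ with $j\in J$. The \emph{direction} of an edge $x$ from a vertex $w$ is the first edge of the shortest path that starts at $w$ and contains $x$. Following the idea of \cite{BBFIPP}, we assemble cochains on $X$ from cochains attached to the vertices.

For each $j\in J$ choose a vertex $w_j$ over $N_j$ with stabilizer $\Gamma_j$. Define a $\Gamma_j$-equivariant map $p_{w_j}$ from the edges at $w_j$ to $\PP^1(\C)$ as follows. An edge lying over a torus is sent to the fixed point of its parabolic stabilizer. The edges lying over spheres have trivial stabilizers, and on them we choose any equivariant map. Extend $p_{w_j}$ to $X$ by giving each edge the value of its direction from $w_j$.

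For any other hyperbolic vertex $w=gw_j$, with $g\in\Pi$, put $p_w=p_{w_j}\circ g^{-1}$. A different choice of $g$ changes $p_w$ by an element of $\PSL_2(\C)$. We may therefore define $\Pi$-invariant functions on $X^4$ by
\[
V_X=\sum_w p_w^*V,\qquad k_X^\pm=\sum_wp_w^*k^\pm,
\]
where $w$ runs over the hyperbolic vertices.

\begin{lem}\label{tree}
$(i)$ On each quadruple these sums have at most one nonzero term, and $(X,V_X,k_X^+,k_X^-)$ is modelled on $\PP^1(\C)$.

$(ii)$ The class $\varphi\in H_b^3(\Pi)$ defined by $V_X$ satisfies $\langle\varphi,[N]\rangle=v_3\|N\|$.
\end{lem}

\begin{proof}
$(i)$ Fix a quintuple of edges. A vertex contributes to a quadruple taken from it only if the five edges have at least four different directions from that vertex. Suppose that $w$ has this property, and let $w'\ne w$. At least three of the edges have directions from $w$ that do not lead to $w'$. These three have the same direction from $w'$, so there are at most three directions from $w'$.

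Thus at most one vertex contributes. If there is such a vertex $w$, the image of the quintuple under $p_w$ serves as the model in Definition \ref{modelled}. Otherwise a constant quintuple does.

$(ii)$ To compute $\varphi|_{\Gamma_j}$, use an edge at $w_j$ as base point. Its $\Gamma_j$-orbit consists of edges at $w_j$, so only the vertex $w_j$ contributes. Hence $\varphi|_{\Gamma_j}$ is the restriction of the bounded volume class of $G_1$, and $\lambda_j(\varphi)=1$. The claim follows from Lemma \ref{pairing} and \eqref{soma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Form $\Theta$ and $b$ on $X\times\PP^1(\R)$ from $V_X$ and $k_X^\pm$. Let $\nu$ be the product of a Dirac measure on $X$ with the round measure on the circle. By Lemma \ref{tree}$(i)$ and Proposition \ref{upper}, the cocycle $(\Theta-\delta b)_\nu$ on $\Pi\times\pi_1(\Sigma)$ has sup norm at most $v_W/2$.

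Its class is the cross product of $\varphi$ with the class of $\Or$, and the latter takes the value $\|\Sigma\|$ on $[\Sigma]$. Evaluating on $[N\times\Sigma]$ and using Lemma \ref{tree}$(ii)$, we obtain
\[
v_3\|N\|\,\|\Sigma\|\le\frac{v_W}2\,\|N\times\Sigma\| .
\]
Proposition \ref{produpper} is the opposite inequality.
\end{proof}

\end{document}
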